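\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\ba}{\mathbf{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\per}{\operatorname{per}}
\newcommand{\st}{\operatorname{st}}

\begin{document}

\title{Equations in Computads}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study systems of equations whose unknowns are $2$-cells of a computad, with
prescribed domains and codomains. When the generators are \emph{many-to-one},
cells are trees, and solving such systems is the \emph{context unification}
problem, which contains Makanin's problem of word equations. For other
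generators, cells are planar string diagrams of arbitrary width. Our main
result is that solvability is decidable for all \emph{anchored} $2$-computads,
those in which no generator has an identity as its codomain. The proof shows
that, in a model of arithmetic, a solution of nonstandard size can always be
shortened.
\end{abstract}

\section*{Introduction and preliminaries}

Two decision problems come with every kind of free structure. The \emph{word
problem} asks whether two terms denote the same element. The \emph{unification
problem} asks whether they can be \emph{made} to denote the same element by
substituting for some of their indeterminates. The second is usually much
deeper. In a free monoid, the word problem is trivial, while the decidability
of unification is Makanin's theorem~\cite{Mak}. In a free multicategory, whose
arrows are trees, unification is known as \emph{context unification}. Its
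decidability was open for some twenty years, until it was proved by
Je\.z~\cite{J}.

The free structures of higher category theory are Street's
\emph{computads}~\cite{S}. Harnik, Makkai and Zawadowski showed that the
many-to-one cells of a many-to-one computad form a free
multicategory~\cite[Theorem~6.1]{HMZ}, and deduced a solution of the word
problem for such computads. Makkai solved the word problem for all
computads~\cite{M1}. Here we take up the unification problem, in dimension two,
for computads whose cells are no longer trees.

Let us fix the setting. Let $\ba$ be the free category on a finite graph, whose
edges we call \emph{$1$-indets}. Let $\Gamma$ be a set of \emph{$2$-indets},
each $x\in\Gamma$ being given with parallel arrows $dx$, $cx$ of $\ba$. The
free extension $\ba[\Gamma]$ of $\ba$ to a $2$-category is a
\emph{$2$-computad}. We call $\Gamma$ \emph{anchored} if no $cx$ is an
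identity. (The word is borrowed from~\cite{M2}. Reversing $2$-cells exchanges
this condition with the corresponding one on domains.) All many-to-one
$2$-computads are anchored, and so are all those whose indets have nonempty
domains and codomains.

A \emph{system} consists of a finite anchored set $\Gamma\,\dot\cup\,\Xi$ of
$2$-indets over $\ba$, divided into \emph{constants} $\Gamma$ and
\emph{unknowns} $\Xi$, and of finitely many \emph{equations} $t=s$ between
parallel $2$-cells of $\ba[\Gamma\,\dot\cup\,\Xi]$. A \emph{solution} consists
of an anchored set $\Gamma'\supset\Gamma$ and a $2$-functor
$\ba[\Gamma\,\dot\cup\,\Xi]\to\ba[\Gamma']$ that fixes $\ba$ and $\Gamma$ and
identifies the two sides of every equation. Our main result,
theorem~\ref{T:main}, says that
\begin{center}
\emph{it is decidable whether a system has a solution.}
\end{center}

As usual in unification, a solution may involve new indeterminates. This cannot
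be avoided. If we insist that $\Gamma'=\Gamma$, the equation $X=X$ already asks
whether there is a $2$-cell between two given arrows. That question contains
the word problem for semigroups, which is undecidable~\cite{Post}.

The theorems of Makanin and Je\.z are special cases. Suppose that $\ba$ has one
object and one $1$-indet, and that all constants and unknowns are many-to-one.
In a solution, a new indet with $m$ inputs and $k$ outputs can be replaced by a
new indet with $m$ inputs and one output, followed on the right by $k-1$ copies
of a new indet with no input and one output. The values of the unknowns then
become trees, and we have context unification, with additional function symbols
allowed. If all constants and unknowns are unary, we keep only the letters of
$\Gamma$ on the path from the input to the output, and we have word equations.
Neither theorem is used below.

The paper is organized as follows. Section~\ref{S:diagrams} describes $2$-cells
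as graphs. In section~\ref{S:minimal}, we view a solution as one graph with
partial symmetries, which identify the occurrences of each unknown. We also
give a method of shortening solutions. From section~\ref{S:limit} on, we assume
that a minimal solution has nonstandard size in a model of arithmetic, so that
the symmetries induce translations between real intervals. The main technical
result is theorem~\ref{T:word}, which cuts the solution along short curves
adapted to any one symmetry. It is there that planarity is decisive.
Section~\ref{S:periodic} shows that a minimal solution has no long periodic
part. Sections~\ref{S:forest} and~\ref{S:sections} show that, without such
parts, the method of section~\ref{S:minimal} applies. This contradiction gives
the algorithm, in section~\ref{S:decide}.

Several ideas come from the one-dimensional theory. The passage from equations
to translations of intervals is Rips's reading of Makanin's work
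(cf.~\cite{GLP},~\cite{BF}), and shortening arguments go back to~\cite{RS}.
Dahmani and Guirardel~\cite{DG} combine the two to solve equations in groups.
Proposition~\ref{P:few} is the analogue of an observation in~\cite{PR}, and the
end of section~\ref{S:periodic} follows the idea of Bulitko's periodicity
lemma~\cite{Bu}. The counting in section~\ref{S:sections} is that of Morse and
Hedlund~\cite{MH}. In dimension two, the word problem is studied in~\cite{DV}.
The unification algorithm of~\cite{Mi} solves a different problem, that of
finding the overlaps of two given cells.

\section{Diagrams}\label{S:diagrams}

This section is a combinatorial form of the calculus of string
diagrams~\cite{JS}. The condition on faces below is a special case of the
criterion for upward planarity in~\cite{BDLM}.

A \emph{piece} is a finite graph of the following kind. Each vertex is labelled
by a $2$-indet $x$. It has a list of \emph{inputs}, one for each letter of
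$dx$, and a nonempty list of \emph{outputs}, one for each letter of $cx$. These
are its \emph{ports}. Each edge, or \emph{wire}, joins an output to an input
bearing the same $1$-indet, and a port lies on at most one wire. The ports on
no wire are \emph{loose}, and their number is the \emph{perimeter} $\per P$ of
the piece $P$. An \emph{embedding} is an injection that preserves labels and
wires. It may send loose ports to ports that are not loose.

Order the ports of a vertex cyclically: the inputs from left to right, then the
outputs from right to left. A \emph{corner} is the gap between two consecutive
ports. A \emph{fork} is the corner between the $i$th and the $(i+1)$st output,
for some $i$. By alternately following a wire and turning through the next
corner, we distribute the corners among closed walks, the \emph{faces}, and
walks from a loose port to a loose port, the \emph{arcs}.

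\begin{definition}
A \emph{diagram} is a connected piece without loose ports that has two
additional vertices: $\top$, with outputs only, and $\bot$, with inputs only.
Their first ports are joined by an unlabelled \emph{side wire}, and so are
their last ports. The face that runs outside the two side wires is the
\emph{outer} face. We require every other face to contain exactly one fork.
\end{definition}

Only the vertices other than $\top,\bot$ are counted in the size of a diagram,
and only they belong to the pieces embedded in it.

\begin{lemma}\label{L:count}
A diagram is a plane graph. Given a simple cycle in it, let $p$ be the number
of vertices at which the cycle uses two outputs and its inside lies between
them. Let $q$ be the number of vertices at which it uses two inputs and its
inside contains the outputs. Then $p-q=1$. In particular, there are no directed
cycles.
\end{lemma}

\begin{proof}
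Let there be $E$ wires and $V$ vertices, including $\top,\bot$. Each vertex but
$\bot$ has one fork fewer than it has outputs. So there are $E-V+1$ forks and
$E-V+2$ faces, and the surface that they define is a sphere. Now let $E'$ wires
and $V'$ vertices lie strictly inside the cycle. The inside contains $E'-V'+1$
faces and, counting vertex by vertex, $E'-V'+p-q$ forks.
\end{proof}

A $2$-cell is a vertical composite of \emph{layers}, i.e.\ of whiskered indets.
To draw it, we start with parallel wires from $\top$ to $\bot$, one for each
letter of its domain, and insert one vertex for each layer just above $\bot$.
The result is a diagram, since the new faces created by an insertion are the
digons between consecutive outputs of the new vertex. The exchange law does not
alter it.

\begin{proposition}\label{P:cells}
For anchored $\Gamma'$, the $2$-cells of $\ba[\Gamma']$ with given domain and
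codomain correspond bijectively to the isomorphism classes of diagrams in which
these can be read at $\top$ and $\bot$.
\end{proposition}

\begin{proof}
Call a vertex \emph{low} if all its outputs go to $\bot$, and \emph{removable}
if they arrive there consecutively and in order. A diagram of positive size has
a low vertex. If a low vertex $v$ is not removable, two consecutive outputs of
$v$ form a cycle which is not the boundary of a face at their fork.
By~\ref{L:count}, the inside of this cycle lies between these outputs. It
therefore contains a vertex and, following outputs, a low vertex. An innermost
choice shows that a removable vertex exists. Removing it leaves a diagram, and
replaces a segment of the codomain by a parallel arrow. By induction, every
diagram comes from a cell.

Suppose that two composites of layers have the same diagram, and let $v$ be the
last vertex of the first one. In the second, no layer after $v$ uses an output
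of $v$. None lies between two outputs of $v$ either, since it would leave a
wire between them. So the exchange law moves $v$ to the last place, and we
conclude by induction.
\end{proof}

The \emph{type} of a piece with numbered loose ports consists of the following
data:
\begin{enumerate}
\item the direction and the $1$-indet of each loose port;
\item the partition of the loose ports by components, and whether every
component has a loose port;
\item the two ends of each arc, and whether it has no fork, one, or more;
\item whether every face has exactly one fork.
\end{enumerate}
There are finitely many types of a given perimeter. When pieces are assembled
by joining loose ports, the type of the result is determined by their types.
Hence \emph{replacing disjoint pieces of a diagram by pieces of the same types
gives a diagram}, with the same domain and codomain.

Two embeddings of a connected piece that agree at one vertex are equal. We
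shall use this constantly, together with the following fact.

\begin{lemma}[Rigidity]\label{L:rigid}
A connected piece embedded in a diagram has no automorphism other than the
identity.
\end{lemma}

\begin{proof}
Otherwise, it has an automorphism of prime order $\ell$, which acts freely.
Some simple cycle of the quotient graph does not lift. Its preimage is a simple
cycle that is rotated by the automorphism. The two sides of the cycle are
preserved, so $\ell$ divides both $p$ and $q$ in~\ref{L:count}. This is
impossible.
\end{proof}

Following \emph{first} outputs from any vertex, we reach $\bot$. We list the
vertices by traversing the resulting tree from $\bot$. To \emph{visit} a vertex
is to list it, and then to examine its inputs in order, visiting every vertex
whose first output arrives there. Thus the vertices of a diagram of size $N$
are identified with $1,\dots,N$, and we may speak of \emph{intervals}.

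\begin{lemma}\label{L:order}
An embedded piece of perimeter $p$ is a union of at most $p$ intervals, on each
of which any other embedding of the piece is a translation.
\end{lemma}

\begin{proof}
Interrupt the traversal whenever it examines a loose input of the piece or
passes through a loose output. The course of each stretch inside the piece is
determined by the piece alone, and different stretches end at different loose
ports.
\end{proof}

A set of vertices of a diagram will be regarded as a piece, with all the wires
between its elements. As for any cut function, we have
\begin{gather}
\per(A\cup B)+\per(A\cap B)\leqslant\per A+\per B,\label{E:sub}\\
\per(A\setminus B)+\per(B\setminus A)\leqslant\per A+\per B.\label{E:posi}
\end{gather}

\section{Minimal solutions}\label{S:minimal}

A \emph{move} in a diagram is an isomorphism between two embedded pieces. Its
\emph{marks} are the wires at the loose ports of these two pieces. A composite
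of moves is a move, defined on the vertices and wires that all the successive
factors carry.

Suppose that we are given some moves, and a set $M$ of wires that contains
their marks and the wires at $\top$ and $\bot$. Cut every wire that can be
carried into $M$ by a sequence of the moves and their inverses. The connected
pieces that remain are the \emph{tiles}.

\begin{lemma}\label{L:tiles}
Each move carries every tile that meets its domain onto a tile. Call two tiles
\emph{equivalent} if a sequence of moves and inverses carries one to the other.
Then the isomorphism between equivalent tiles is unique, and representatives of
the classes have total perimeter at most $2|M|$.
\end{lemma}

\begin{proof}
The first statement holds because the set of cut wires is invariant and
contains the marks. The second is~\ref{L:rigid}. Every loose port of a tile can
be carried to a port of a wire in $M$. By uniqueness, different loose ports of
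the representatives are never carried to the same port.
\end{proof}

Fix a system and a solution. Place the diagrams of the values of the left hand
sides next to each other, disregarding $0$-cells, so as to get a single diagram
$G$. Its size $N$ is the \emph{size} of the solution. The right hand sides give
the same diagram. So $G$ is partitioned in two ways, \emph{left} and
\emph{right}, into \emph{occurrences} of constants and of values of unknowns.

For any two occurrences of one unknown, on either side, there is a move from
one to the other. These moves are the \emph{generators}. Let $M$ consist of the
wires at the loose ports of occurrences and the wires at $\top$ and $\bot$. The
number of generators and $|M|$ are bounded in terms of the system. Let $L$ be
the graph on the vertices of $G$ that has an edge from $x$ to $fx$ for every
generator $f$ defined at $x$.

\medskip

\noindent\textbf{An important observation.} If a cycle lies in an occurrence,
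then the faces inside it in the diagram of the unknown's value are faces of
$G$. So its inside is the same in both diagrams. Consequently, \emph{a
composite of generators and their inverses that carries a cycle also carries
its inside onto the inside of the image}.

\medskip

A solution is \emph{minimal} if its size is least possible.

\begin{proposition}\label{P:few}
In a minimal solution, every component of $L$ contains an end of a wire of $M$,
and every vertex has at most $2|M|$ ports.
\end{proposition}

\begin{proof}
By~\ref{L:tiles}, it suffices to show that the tiles defined by the generators
and $M$ are single vertices. Let $t$ be a tile with more than one vertex, and
$e$ a loose port of $t$. We can carry $t$ to a place where $e$ is a loose port
of an occurrence $X$ of an unknown, with $t\subset X$.

By the observation above, $e$ is not inside a cycle of $t$. Suppose that $e$ is
an input. In the diagram of $X$ it is wired to $\top$, so the faces on its two
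sides have their forks at $\top$. Thus an arc of $t$ that contains a fork has
outputs at both ends.

Let $t$ have $V$ vertices, $E$ wires and $O$ loose outputs. It has $E+O-V$
forks. Its $E-V+1$ bounded faces are faces of $G$, so $O-1$ forks lie on arcs,
at most one on each. It follows that the loose outputs are consecutive around
$t$, and that $t$ has the type of a single vertex. The $1$-indets at its inputs
and outputs form parallel arrows, as one sees by labelling the faces of the
diagram of $X$ with $0$-cells.

Introduce a new indet of this type for each class of such tiles, and contract
the tiles in the values of all the unknowns. Both sides of the equations become
the same contraction of $G$. By~\ref{P:cells}, we have a smaller solution.
\end{proof}

We now describe the first of our two ways of shortening a solution.

\begin{definition}
Let $S$ be a set of vertices that contains the ends of the wires of $M$ (other
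than $\top,\bot$). Its \emph{towers} are the components of $L-S$, and its
\emph{height} $h(S)$ is one more than the largest size of a tower. We call $S$
a \emph{$c$-section} if $\per S\leqslant c$ and each tower is joined to $S$ by
at most $c$ edges of $L$.
\end{definition}

\begin{proposition}\label{P:pump}
There is a number $\nu$, computable from $c$ and the system, with the following
property. If $S_1,\dots,S_\nu$ are $c$-sections of a minimal solution, then
$N\leqslant\nu\,h(S_i)\,|S_j|$ for some $i<j$.
\end{proposition}

\begin{proof}
In this proof, ``bounded'' means bounded in terms of $c$ and the system. Let
$S$ be a $c$-section. Enlarge $M$ by the wires that leave $S$, and by their
images under the generators and their inverses. Restrict each generator $f$ to
the vertices $x$ with $x,fx\notin S$, and form the tiles for these restricted
moves. There are boundedly many classes of tiles, of bounded perimeter. A
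generator, or its inverse, carries a tile outside $S$ either to an equivalent
tile or into $S$.

The domain of a generator $f$ thus falls into \emph{parts} of four kinds:
\begin{enumerate}
\item tiles outside $S$ that are carried to tiles outside $S$;
\item tiles outside $S$ that are carried into $S$;
\item pieces in $S$ that are carried onto tiles outside $S$;
\item the piece formed by the $x\in S$ with $fx\in S$.
\end{enumerate}
The tiles of one class outside $S$ correspond to the vertices of one tower. So
there are boundedly many parts of kinds 2--4, and they have bounded perimeter.
Cut $S$ along the enlarged $M$, and along the wires at the loose ports of these
parts and of their images. The \emph{atoms} are the resulting components of
$S$, together with one representative of each class of tiles outside $S$. Then
$G$ is assembled from copies of the atoms, at most $h(S)$ copies of each.

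On a part of kind 2--4, the generator is an isomorphism between two bounded
assemblies of atoms. Number the atoms and their loose ports. Let the
\emph{state} of $S$ record the types of the atoms, which of them are
occurrences of which constants, and the list of these pairs of assemblies, each
with the induced bijection of loose ports. The number of possible states is
bounded.

If $\nu$ is large enough, some $S_i$ and $S_j$, $i<j$, have the same state. In
the decomposition of $G$ given by $S_i$, replace every copy of an atom by the
corresponding atom of $S_j$. Each occurrence of an unknown is replaced by a
piece of the same type, and the constants are unchanged. Each part of a
generator is still isomorphic to its image, with the same bijection of loose
ports: for kind 1 this is trivial, and for the other kinds it holds because the
states agree. These isomorphisms fit together. So all occurrences of an unknown
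receive the same new value, and we have a new solution.

By~\ref{P:few}, every tower is adjacent to $S_j$. Hence every atom of $S_j$ can
be carried into $S_j$, and has at most $|S_j|$ vertices. The new solution
therefore has size at most $\nu\,h(S_i)|S_j|$, if $\nu$ also exceeds the number
of atoms.
\end{proof}

\section{Passing to the limit}\label{S:limit}

Let $\mathsf T$ be Peano arithmetic. To spare the reader any question of
formalization, we add to it as axioms the finitely many facts about finite
graphs that were proved above or are used below as well known (Euler's formula,
planar duality, and so on). The theory $\mathsf T$ is true and recursively
axiomatized. Until the end of section~\ref{S:sections} we make the following

\medskip

\noindent\textbf{Assumption.} A standard system has, in some model of
$\mathsf T$, a minimal solution $G$ of nonstandard size $N$.

\medskip

Pieces, moves and sets of vertices are always understood to be coded in the
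model. We use \emph{overspill}: a coded set with infinitely many elements has a
nonstandard number of elements. The letters $\eps,\delta$ denote positive
standard rationals.

A set $A$ of vertices is \emph{null} if $|A|/N$ is infinitesimal, and
\emph{large} otherwise. A piece is \emph{thin} if its perimeter is standard,
and a move is thin if its domain is. Thinness is preserved by Boolean
operations, by images under thin moves, and by composition. A \emph{word} is a
composite of a standard number of generators and their inverses. Words are
thin.

Send the vertex $x$ to the standard part $\st(x/N)\in[0,1]$. A \emph{germ} is a
point of $[0,1]$ together with a choice of its left or right side. The germs
form a compact space $\Omega$, whose clopen sets are the finite unions of
intervals. By~\ref{L:order}, a thin set has a clopen \emph{shadow} in $\Omega$,
which is empty exactly when the set is null. Likewise, a thin move induces
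finitely many translations between intervals, which we call its \emph{bands}.
The bands of the generators define a graph $L_\Omega$ on the germs.

We need one result about families of bands.

\begin{theorem}[Imanishi; {\cite[Theorem~3.1]{GLP}}]\label{T:im}
Given finitely many translations between intervals, the space of germs is a
finite disjoint union of invariant clopen sets, on each of which either all
orbits are finite and of bounded size, or all orbits are dense.
\end{theorem}

The sets of the second kind are the \emph{minimal components}. In~\cite{GLP}
the theorem is stated for open intervals, with finitely many exceptional points
removed. The present form follows, because a germ has a finite orbit exactly
when the nearby points on its side do.

\begin{definition}\label{D:narrow}
A thin move is a \emph{drift} on the real interval $J$ if it translates an
interval with shadow $J$ by an amount $\tau\neq0$ such that $\tau/N$ is
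infinitesimal.

A clopen set $J$ is \emph{narrow} if there is a standard $p$ such that, for
every interval $J'\subset J$ and every $\eps$, some set of perimeter at most
$p$, with at most $\eps N$ vertices, has a shadow that meets $J'$.
\end{definition}

\section{The tiles of a single word}\label{S:word}

We start with a simple construction, which will also be used in
section~\ref{S:sections}. Take a finite graph in which some vertices are
declared \emph{terminals}. Repeatedly delete non-terminal vertices of valence
at most one. In what remains, the \emph{nodes} are the terminals and the
vertices of valence at least three. The \emph{chains} are the paths between
nodes that have no node in their interior.

\begin{lemma}\label{L:nodes}
Deleting an edge, or adding a terminal, changes the sets of nodes and of chains
by an absolutely bounded number of elements.
\end{lemma}

\begin{proof}
Deleting an edge destroys at most one chain. An end of that chain may be left
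with valence two, and then two chains merge. If the chain was a loop, its end
may be left with valence one. Then one more chain disappears, and two chains
may merge at its other end. A new terminal adds at most one path to what
remains, and subdivides at most one chain or cycle.
\end{proof}

Now let $h$ be a word. Form the tiles for the single move $h$, cutting its
marks and the wires at $\top$ and $\bot$. The \emph{graph of tiles} has these
tiles, $\top$ and $\bot$ as vertices, and the cut wires as edges.
By~\ref{L:tiles}, it has standard valence.

\begin{theorem}\label{T:word}
There are a standard $w$ and a spanning tree of the graph of tiles such that
the two sides of any edge of the tree are joined by at most $w$ wires.
\end{theorem}

\begin{proof}
Choose a spanning tree in each tile, the same one in equivalent tiles. Contract
these trees and delete the other wires of the tiles. This realizes the graph of
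tiles as a plane graph $K$.

In this proof, ``almost all'' means all but a standard number. The word $h$
acts on almost all vertices, edges and bounded faces of $K$. The edges form a
standard number of orbits, none of them periodic. The vertices and the bounded
faces also form a standard number of orbits. Call a set \emph{stable} if $h$
and $h^{-1}$ preserve it, with a standard number of exceptions.

\begin{claim}\label{C:area}
There is an antisymmetric rational function $\varphi$ on the oriented edges of
$K$, whose sum around each bounded face is $1$, such that
$\varphi(he)=\varphi(e)$ for almost all $e$.
\end{claim}

\begin{proof}
Choose any $\varphi_0$ whose sum around each bounded face is $1$. Its sum along
a simple cycle is, up to sign, the number of faces inside. If the cycle is in
the domain of $h$, then so is its inside, by the observation in
section~\ref{S:minimal}. Hence $\varphi_0\circ h-\varphi_0$ is the coboundary
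of a function $u$ on the vertices in the domain of $h$. Working along each
orbit, find $\psi$ with $\psi(hx)-\psi(x)=u(x)$, except at one vertex of each
periodic orbit. Let $\varphi$ be $\varphi_0$ minus the coboundary of $\psi$.
\end{proof}

We shall construct a spanning tree of the \emph{dual} of $K$, of standard
depth, by eliminating orbits of bounded faces. At each stage, we have a union
of \emph{eliminated} orbits and a stable set $R$ of edges. The duals of these
edges form a forest of standard depth on the faces. Each of its trees contains
exactly one face that has not been eliminated, its \emph{root}. Initially,
nothing is eliminated and $R$ is empty.

The graph $K-R$ is connected. Its nodes and chains, with $\bot$ as the only
terminal, form a plane graph $K^\circ$, whose faces correspond to the roots.
By~\ref{L:nodes}, $h$ and $h^{-1}$ carry almost all nodes and chains to nodes
and chains. A \emph{flag} is a chain with a chosen end and a chosen side. It
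\emph{belongs} to the face of $K$ on that side of the edge at that end. The
\emph{size} of a root is the number of flags that belong to the faces in its
tree. We maintain the following condition.
\begin{itemize}
\item[$(*)$] For each edge of $R$, only a standard number of flags belong to
the faces that this edge separates from their root.
\end{itemize}

By $(*)$ and the stability of $R$, almost all flags of the roots $x$ in the
domain of $h$ are carried to flags of $hx$, and conversely. So the size varies
by a standard amount along each orbit of roots. Call a bounded face of
$K^\circ$ \emph{short} if its size is standard. The short faces then form a
union of orbits, and their sizes have a standard bound $\lambda$. All nodes but
$\bot$ have valence at least three. By Euler's formula, there is a short face
as long as there is a bounded one.

\begin{claim}\label{C:ball}
There is a standard $r$ such that every ball of radius $r$ in $K^\circ$ meets a
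face that is not short.
\end{claim}

\begin{proof}
Divide the nodes and the oriented chains into a standard number of
\emph{classes}, each consisting of successive images under $h$, and number the
members of each class consecutively. We can do this so that, on each class of
chains, the following are constant: the sum of $\varphi$, the classes of the
two ends, and the difference of their numbers. A path of length $r$ changes the
number of a node by a sum of $r$ such differences. Hence a ball $B_r$ has at
most $C(2r+1)^C$ nodes, with $C$ standard.

The sum of $\varphi$ around a short face is at least $1$. Regard the values of
$\varphi$ on the classes of chains as unknowns. We have a standard number of
linear inequalities, with standard coefficients, and they have a solution. So
they have a standard solution $\varphi'$.

Suppose that all the faces that meet $B_r$ are short, and let $U$ be the set of
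these faces. Then $|B_r|\leqslant\lambda|U|$, and $|U|$ is at most the sum of
$\varphi'$ along the boundary of $U$. The chains on this boundary have their
ends in $B_{r+\lambda}\setminus B_r$. It follows that
$|B_{r+\lambda}|\geqslant(1+\eps)|B_r|$, for an $\eps$ that depends neither on
$r$ nor on the centre. This cannot go on up to an arbitrarily large standard
radius, because the growth is polynomial.
\end{proof}

Thus every short face is within a standard dual distance of a face that is not
short. Apart from a standard number of exceptions, $h$ carries a short face to
a short face, with its boundary and its short neighbours, and so does $h^{-1}$.
Hence this distance is preserved at almost all short faces. For each short
face, choose a chain that separates it from a face at a smaller distance, and
an edge at one end of this chain. Choosing along orbits, we get a stable set of
edges. Add it to $R$, and eliminate the short faces.

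The new dual forest has standard depth. The new flags are among the old ones,
when viewed as sides of edges at vertices. Each new edge is attached at an old
flag, and it separates from the root only a standard number of trees of short
faces. So $(*)$ persists.

Every stage eliminates an orbit. After a standard number of stages, $R$ is dual
to a spanning tree of standard depth $D$. Then $K-R$ is a spanning tree of $K$.
The cuts defined by its edges are dual cycles, of length at most $2D+1$.
\end{proof}

\begin{corollary}\label{C:split}
Let $h$ be a word.
\begin{enumerate}
\item For every $\eps$, the vertices outside the large tiles of $h$ can be
partitioned into a standard number of thin sets, each with at most $\eps N$
vertices.
\item If $h$ is a drift on $J$, then $J$ is narrow.
\end{enumerate}
\end{corollary}

\begin{proof}
Consider a tree of bounded valence, with weights at most $\eta$ on its
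vertices. By cutting off minimal branches of weight at least $\eta$, we divide
it into subtrees of weight at most $C\eta$, all but one of which have weight at
least $\eta$. Here $C$ depends only on the valence.

For part~1, there is a standard number of large tiles. Remove them from the
tree of~\ref{T:word}, and weigh the other tiles by their sizes.

For part~2, we may take $J'$ to lie in the interior of $J$. Weigh each tile by
the number of its vertices in an interval with shadow $J'$. A tile of positive
weight is null. Indeed, for a vertex $x$ of that interval, the vertices
$x,x+\tau,x+2\tau,\dots$ lie in infinitely many different equivalent tiles.
With $\eta$ a small standard fraction of $N$, we get an arbitrarily large
standard number $q$ of subtrees, all but one of large weight. Their total
perimeter is at most $2wq$ plus a constant. For large $q$, one of those of
large weight has perimeter at most $4w$ and at most $\eps N$ vertices.
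\end{proof}

\section{Periodicity}\label{S:periodic}

A \emph{tight pair} $(I,A)$ consists of a nonempty interval $I$ and a set
$A\supset I$, such that every proper subset of $A$ that contains $I$ has a
greater perimeter than $A$.

\begin{lemma}\label{L:windows}
For every vertex $v$ and all $p,\eps$, there are $2p+1$ intervals of length
$5\eps N$, called \emph{windows}, with the following property. If $(I,A)$ is a
tight pair with $v\in A$, $\per A\leqslant p$ and $|A|\leqslant\eps N$, then
$I$ lies in a window.
\end{lemma}

\begin{proof}
Take a maximal family of $m$ such pairs whose intervals are more than $\eps N$
apart. Let $(I,A)$, $(I',A')$ be two of them. Then $A$ meets $I'$ or $A'$ meets
$I$. Otherwise, $A\setminus A'$ and $A'\setminus A$ would be proper subsets
containing $I$ and $I'$, contrary to~\eqref{E:posi}. By~\ref{L:order}, each $A$
meets at most $p$ of the intervals. So $\binom m2\leqslant mp$, i.e.\
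$m\leqslant 2p+1$. Centre the windows at these intervals.
\end{proof}

Call a tight pair \emph{good} if $I$ is large and no subset of $A$ that
contains a large subinterval of $I$ has a smaller perimeter than $A$. Then $A$
is connected. Every thin set that contains a large interval $I_0$ contains a
good pair with $I\subset I_0$, of no greater perimeter: first minimize the
perimeter, and then minimize the set under inclusion.

Suppose that a connected set $A$ meets the domain of a move, and contains no
end of a mark of that move. Then the move carries $A$ and all the wires at $A$,
and it preserves the perimeters of the subsets of $A$. If it translates $I$, it
therefore carries a tight pair $(I,A)$ to a tight pair.

\begin{theorem}\label{T:nodrift}
There is no drift on a narrow interval.
\end{theorem}

\begin{proof}
Let $h$ be a drift on the narrow interval $J$. Shrinking $J$ and inverting $h$
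if necessary, we may assume that $\tau>0$. We shall find a long periodic piece
of $G$, and then shorten the solution.

\medskip

\emph{Finding a periodic piece.} Take $p$ from~\ref{D:narrow}, and consider the
windows of all the ends of marks of $h$. Their number does not depend on
$\eps$. For small $\eps$, some subinterval of $J$ of length $10\eps$ avoids
them. Choose a good pair $(I,A)$ with $I$ in the first tenth of this
subinterval, $\kappa=\per A\leqslant p$ and $|A|\leqslant\eps N$. Let
$m=\lfloor4\eps N/\tau\rfloor$. By induction, for $i\leqslant m$, the pair
$(h^iI,h^iA)$ is defined and tight, and $h^iA$ contains no end of a mark.

Put $D_i=A\cup hA\cup\dots\cup h^iA$. The set $D_{i-1}\cap h^iA$ is the image
of a subset of $A$ that contains a large subinterval of $I$. So its perimeter
is at least $\kappa$, and~\eqref{E:sub} gives $\per D_i\leqslant\kappa$ for all
$i\leqslant m$.

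We have $D_i\setminus D_{i-1}=h^iP_i$, where $P_i$ is the set of $x\in A$ that
do not return to $A$ within $i$ steps. If the two ends of a wire of $A$ have
different return times, then the wire is carried to one that leaves $A$ at the
earlier of these times. The first return map is injective, so there are at most
$\kappa$ such wires. Hence the decreasing sequence $P_i$ takes a standard
number of values.

The set $D_m$ contains an interval of length $m\tau$ in $J$. For standard $i$,
the set $D_i$ contains at most $\eps N$ of its vertices, up to a null set. It
follows that there is a range of nonstandard length on which $P_i$ has a
constant value $P$, and for which the disjoint union of the $h^iP$ is large.
The set $P$ itself is null.

Any union of consecutive sets $h^iP$ in this range has perimeter at most
$2\kappa$. So, of any $2\kappa+1$ consecutive copies of a loose port of $P$,
one is wired to one of the same $2\kappa+1$ copies of $P$. Since $h$ carries
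wires, all copies of that port are wired in the same way. We have found a large
segment of a periodic graph $Z$ without loose ports, made of \emph{slices}
$Z_i$, with a \emph{shift} $\theta$ that maps $Z_i$ onto $Z_{i+1}$.

The slices are thin, and no component of $Z$ lies within a standard number of
slices, because $G$ is connected. So $Z$ has a standard number of components,
each invariant under a standard power of $\theta$. Replace $Z$ by one whose
part in our segment is large. By grouping a standard number of slices into one,
and calling the new slice $P$ again, we can arrange the following.
\begin{enumerate}
\item[(i)] Wires join only equal or adjacent slices.
\item[(ii)] Each $Z_i$ lies in one component of $Z_{i-1}\cup Z_i\cup Z_{i+1}$.
\item[(iii)] Once a path of first outputs is two slices away from its start,
the rest of it is mapped into itself by $\theta$ or by $\theta^{-1}$.
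\end{enumerate}
For (iii), note that the wire by which such a path first enters a slice
determines the wire by which it first enters the next one. This is a partial
map on a standard finite set, and some power of it is idempotent.

\medskip

\emph{Comparing periodic pieces.} A \emph{tube} is an embedding of a large
segment of $Z$ into $G$, or into the diagram of the value of an unknown. A
vertex of a tube is \emph{inner} if the portions of the tube on both sides of
its slice are large.

\begin{claim}\label{C:align}
If two tubes have a common inner vertex $x$, then, on a smaller tube around
$x$, they differ by an automorphism of $Z$ that conjugates $\theta$ to
$\theta^{\pm1}$.
\end{claim}

\begin{proof}
Take a segment of the second tube around $x$, with about $\eps N$ vertices, and
let $C$ be the component of $x$ in it. This is a thin set. By (ii), it contains
all but a standard number of the slices of the first tube that it meets. For
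small $\eps$, it therefore cannot reach an end of the first tube, and so it
lies inside it.

Let $\sigma$ be the path of first outputs from $x$. By (iii), after inverting
the shifts if necessary, the shifts of the two tubes advance $\sigma$ by $s$
and $s'$ steps, apart from a null initial portion. They commute at a vertex of
$\sigma$, and hence on a smaller tube around $x$. The second shift thus extends
to a map $\gamma:Z\to Z$ that preserves labels and wires and commutes with
$\theta$. The maps $\gamma^s$ and $\theta^{s'}$ agree at a vertex, so they are
equal. Hence $\gamma$ is an automorphism, with $|P|s'/s$ orbits.

The transition from the second tube to the first extends to a map
$\alpha:Z\to Z$ that preserves labels and wires and turns the second shift into
$\gamma$. It is onto, since $Z$ is connected. So $|P|s'/s\leqslant|P|$. By
symmetry, $s=s'$. Therefore $\gamma=\theta$, and $\alpha$ is bijective.
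\end{proof}

\emph{Shortening.} In a given diagram, consider the equivalence relation on
inner vertices generated by ``being inner vertices of one tube''. Call its
classes \emph{blocks}. The \emph{mass} of a block is the supremum of
$\st(|B|/N)$, over the unions $B$ of a standard number of tubes contained in
it. Blocks are disjoint, so finitely many have any given mass.

The type of a segment of $i+1$ slices is determined by the type of a segment of
$i$ slices. Hence there are standard $m_0,q$ such that the segments of $m_0$
and of $m_0+k$ slices have the same type, whenever $q$ divides $k$. To
\emph{shorten a block by $k$} is to replace, somewhere in it, a segment of the
second kind by one of the first. The result is a diagram. It does not depend on
the place chosen, since the place can slide along a tube and, by~\ref{C:align},
pass from one tube to another. Shortening by $k$ and by $k'$ amounts to
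shortening by $k+k'$.

Consider the left partition of $G$ into occurrences. A block of $G$ that
contains no wire between left occurrences is a block of one occurrence. Only
finitely many blocks contain such a wire. By~\ref{C:align}, these wires divide
each of them into finitely many blocks of occurrences, whose masses add up to
its mass. The same holds on the right.

Let $\Lambda$ be the finite set consisting of the masses of these divided
blocks, the masses of their parts on both sides, and the mass of one arbitrary
block of $G$. The additive relations just mentioned form a homogeneous linear
system with integer coefficients, which has a positive real solution. So we can
choose positive multiples $k(\lambda)$ of $q$, for $\lambda\in\Lambda$, that
satisfy the same relations.

In the value of every unknown, shorten each block of mass $\lambda\in\Lambda$
by $k(\lambda)$. On either side of the equations, the effect is to shorten each
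block of $G$ of mass $\lambda\in\Lambda$ by $k(\lambda)$. We have a smaller
solution, contrary to minimality.
\end{proof}

By~\ref{C:split} and~\ref{T:nodrift}, no word is a drift. This has three
consequences. Call two germs \emph{inseparable} if they lie in the shadows of
the same thin sets. The classes of this relation, the \emph{fibres}, are
closed, and words carry fibres onto fibres.

\begin{corollary}\label{C:limit}
\begin{enumerate}
\item Fix a standard $r$ and finitely many sets, each a union of a standard
number of intervals. Outside a null set, the $r$-neighbourhood in $L$ of any
vertex is isomorphic to the $r$-neighbourhood in $L_\Omega$ of a germ, in a way
that respects generators and membership in the given sets.
\item All components of $L_\Omega$ are infinite.
\item Every fibre has measure zero. Hence, for every $\eps$, there is a
partition of $G$ into a standard number of thin sets with at most $\eps N$
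vertices each.
\end{enumerate}
\end{corollary}

\begin{proof}
Divide $G$ into a standard number of intervals, on each of which every word of
length at most $2r+1$ is undefined or a translation, and membership of the
images in the given sets is constant. On a large interval, a word that fixes
the germs fixes the vertices, since it is not a drift. This proves part~1.

A finite component of $L_\Omega$ would thus give a large set of vertices whose
components in $L$ have standard size. But $L$ has a standard number of
components, by~\ref{P:few}. This proves part~2.

Suppose that some fibre has positive measure. It has finitely many images under
words. By part~2, some word $h$ maps one of them, $\Phi$, onto itself and moves
a germ of $\Phi$. By part~1 of~\ref{C:split}, $\Phi$ lies in the shadow of a
large tile $t$ of $h$. Then $ht$ meets $t$, so $ht=t$, and $h$ is the identity
on $t$ by~\ref{L:rigid}. This is a contradiction. The partition is obtained by
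compactness.
\end{proof}

\section{A spanning forest}\label{S:forest}

We shall use the following count twice. Suppose that we have a standard number
of disjoint thin sets, called \emph{cells}, in $G$ or in a standard number of
copies of $G$. Let $g$ be an injective map that is a thin move on each cell. A
\emph{cylinder} of length $j$ is the set of $x$ such that $x,gx,\dots,g^{j-1}x$
lie in a prescribed sequence of cells.

\begin{lemma}\label{L:cyl}
There is a standard $c$ such that, for every $j$, the cylinders of length $j$
have total perimeter at most $cj$.
\end{lemma}

\begin{proof}
Within $j$ steps, a loose port of a cylinder is carried to a loose port of a
cell or to a port of a mark of $g$. Otherwise, the other end of its wire would
lie in the same cylinder. The number of these special ports is standard, and
$g$ is injective.
\end{proof}

The \emph{$\delta$-trimmed} graph is obtained from $L_\Omega$ by deleting every
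edge whose source is within $\delta$ of an end of the domain of its band.

\begin{proposition}\label{P:trim}
The bands of the generators can be subdivided at finitely many points so that,
for every $\delta$, the components of the $\delta$-trimmed graph are finite and
of bounded size.
\end{proposition}

\begin{proof}
By~\ref{T:im}, it suffices to exclude infinite components. Suppose that, for
some subdivision and some $\delta$, there is one. Then there is an interval
$J$, in a minimal component $W$ of $L_\Omega$, which is translated by
infinitely many different amounts by words. Moreover, all the intermediate
images of $J$ stay at distance at least $\delta/2$ from the ends of the bands
that are used.

\begin{claim}
Such a component $W$ is narrow.
\end{claim}

\begin{proof}
Comparing nearby images of $J$, we find an interval $J_0\subset W$ that is
translated by words through arbitrarily small amounts, of both signs. These
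amounts lie in a finitely generated group. So there are arbitrarily small
rationally independent ones, $\alpha,\beta>0$.

By part~3 of~\ref{C:limit}, the shadow of some thin set has an endpoint $a$ in
the interior of $J_0$. Fix a neighbourhood of $a$ that contains no other
endpoint, and take $\alpha,\beta$ much smaller than this neighbourhood. Boolean
combinations of translates of the thin set give disjoint thin sets $C_1,C_2$
whose shadows, near $a$, are $[a,a+\beta]$ and $[a+\beta,a+\beta+\alpha]$. Let
$g$ be the word that translates by $\alpha$ on $C_1$, and the word that
translates by $-\beta$ on $C_2$. We may shrink the cells so that $g$ is defined
and injective, without changing their shadows near $a$.

On $[a,a+\alpha+\beta]$, the map $g$ induces an irrational rotation. Hence the
shadows of at least $j$ cylinders of length $j$ meet this interval.
By~\ref{L:cyl}, at least $j/2$ of these cylinders have perimeter at most $2c$.

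Now let an interval $J'\subset W$ and $\eps$ be given. By minimality and
compactness, there is a standard $r$ such that every germ of $W$ is carried
into $J'$ by a word of length at most $r$. Only a standard number of vertices
are within distance $r$, in $L$, of an end of a wire of $M$. For large $j$, one
of our disjoint cylinders avoids them all and has at most $\eps N$ vertices.
Take a component of it whose shadow meets $W$. A word carries this component to
a set of the same size and perimeter whose shadow meets $J'$.
\end{proof}

We can now choose the subdivision. Let $p$ witness the narrowness of all the
narrow minimal components of $L_\Omega$. For each $\eps$, take the windows
of~\ref{L:windows} for all the ends of wires of $M$. Their number is
independent of $\eps$. Along some sequence $\eps\to0$, their positions converge
to a finite set $E\subset[0,1]$. Subdivide the bands so that no point of $E$ is
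interior to the domain or the range of a band.

Suppose that there is still an infinite component, with $\delta$, $J$ and $W$
as above. Choose $\eps$ in the sequence so small that the windows are within
$\delta/4$ of $E$. As $W$ is narrow, there is a good pair $(I,A)$ with
$\per A\leqslant p$, $|A|\leqslant\eps N$ and the shadow of $I$ in $J$. The
intermediate images of $I$ avoid the windows. So, by induction on their length,
all our infinitely many words carry the whole of $A$.

Infinitely many of the images of $I$ lie in one interval of $W$. By overspill,
there is a nonstandard number of embeddings of $A$ that translate $I$, by
different amounts, into this interval. Two of the amounts differ by a null
quantity. The corresponding embeddings define a drift on a narrow interval,
contrary to~\ref{T:nodrift}.
\end{proof}

From now on, the bands are subdivided in this way. Cycles will be finite sets
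of edges, added modulo $2$.

\begin{lemma}\label{L:short}
There is a standard $r$ such that every cycle of $L_\Omega$ is a sum of cycles
of length at most $r$.
\end{lemma}

\begin{proof}
Let there be $m$ bands, and regard them as translations between closed real
intervals. A cycle $z$ in the resulting graph can be slid to the left and to
the right until one of its edges reaches an end of its band. Call the total
room its \emph{width}. The cycles of $L_\Omega$ come from cycles of positive
width. By~\ref{P:trim}, for each $\omega>0$, the simple cycles of width at
least $\omega$ have bounded length. The width of a simple cycle is determined
by its sequence of bands, so these cycles have finitely many widths.

Let $\rho(z)\in(\mathbb Z/2)^m$ record the bands whose rightmost edge belongs
to $z$. Let $V_\omega$ be the set of $\rho(z)$, for the cycles $z$ that can be
slid to the left by $\omega$. It is a subspace, and it grows as $\omega$
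decreases. So it is constant for $0<\omega\leqslant\omega_0$, for some
$\omega_0$.

Take a simple cycle $z$ of width $\omega<\omega_0$, slid as far right as
possible. There is a cycle $z'$ with $\rho(z')=\rho(z)$ that can be slid to the
left by $\omega_0$. Then $z+z'$ can be slid to the left by $\omega$, and also a
little to the right. So, throughout its range of positions, $z$ is a sum of
simple cycles of greater width. By downward induction on the finitely many
widths that are at least $\omega$, it is a sum of simple cycles of width at
least $\omega_0$.
\end{proof}

A subgraph of $L$ is \emph{thin} if it is obtained by restricting each
generator to a thin set. It then has a shadow in $L_\Omega$.

\begin{proposition}\label{P:forest}
There are a thin subgraph $L'$ of $L$ and a standard $b$ such that the shadow
of $L'$ is a forest, in which the two ends of every edge of $L_\Omega$ are at
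distance at most $b$.
\end{proposition}

\begin{proof}
Let $V$ be a thin set whose shadow contains the germs at the ends of all bands.
Let $E_1$ consist of the edges of $L$ whose sources are within distance $r$ of
$V$, with $r$ as in~\ref{L:short}. Let $E_2$ consist of the edges whose sources
are not in $V$. The shadow of $E_2$ has components of bounded size,
by~\ref{P:trim}. We claim that the same holds for $E_1$, if $V$ is small
enough.

Let $\Phi_1,\dots,\Phi_k$ be the fibres that contain germs within distance
$r+1$ of those at the ends of bands. Choose disjoint shadows $U_i\supset\Phi_i$
of thin sets, so small that a generator or its inverse takes a germ of $U_i$
into $U_j$ only if it maps $\Phi_i$ onto $\Phi_j$. Apply~\ref{T:im} to the
edges with both ends in $\bigcup U_i$. The set $\bigcup\Phi_i$ is closed,
invariant and of measure zero, so it meets no minimal component. Thus it has a
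clopen neighbourhood in $\bigcup U_i$ on which the orbits have bounded size. By
compactness, we can choose $V$ so that every germ within distance $r+1$ of its
shadow lies in this neighbourhood. This proves the claim.

Put $E_0=E_1\cap E_2$. We choose thin subgraphs $F_0\subset F_1,F_2$ such that
the shadow of $F_i$ is a spanning forest of the shadow of $E_i$. To do so, form
the tiles for the moves that constitute $E_i$, cutting also, when $i>0$, the
marks of the moves that constitute $F_0$. For each class with a standard number
of tiles, choose a spanning tree of the graph formed by these tiles and the
moves between them, extending $F_0$ when $i>0$. The other classes occupy a null
set, by part~1 of~\ref{C:limit}.

Let $L'=F_1\cup F_2$. The bound $b$ clearly exists. We show that the shadow of
$L'$ has no cycle, using the same letters for shadows. By~\ref{L:short}, a
cycle $z$ in $L'$ is $z_1+z_2$, with $z_i$ a cycle in $E_i$. An edge of $z_1$
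that is not in $F_1$ must lie in $E_0$. Adding the same cycles of $E_0$ to
$z_1$ and $z_2$, we can arrange that $z_1\subset F_1$, so that $z_1=0$. Then
$z\subset L'\cap E_2=F_2$, and $z=0$.
\end{proof}

\section{Small sections}\label{S:sections}

\begin{proposition}\label{P:sections}
There is a standard $c$ such that, for every $\eps$, there is a $c$-section of
standard height with at most $\eps N$ vertices.
\end{proposition}

\begin{proof}
We keep $L'$ and $b$ fixed. In this proof, ``bounded'' means bounded by a
standard number that does not depend on $\eps$.

A \emph{dart} is an oriented edge of $L'$. The darts form a thin set in a
standard number of copies of $G$, one copy for each generator and orientation.
Fix a cyclic order on these copies. Let $g$ send a dart arriving at $y$ to the
dart leaving $y$ that follows its reverse in this order. Then $g$ is a
permutation, and we call its orbits \emph{tours}. It is a thin move on each
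cell of a suitable thin partition. On germs, $g$ has no periodic point, because
the shadow of $L'$ is a forest whose components are all infinite.

\begin{claim}\label{C:tour}
There is a set $Y$ of darts, of bounded perimeter and with at most $\eps N$
elements, which meets every segment of a tour of some standard length.
\end{claim}

\begin{proof}
We first choose the cells. Suppose that a clopen set of germs $C$ is invariant
under a power of $g$. The endpoints of $C,gC,g^2C,\dots$ form a finite set,
which is preserved by $g^{\pm1}$ except at the ends of their bands. Since there
are no periodic points, each of these endpoints lies on a finite segment of an
orbit that runs from an end of a band of $g^{-1}$ to an end of a band of $g$.
There are finitely many such segments. So the nonempty sets $C$ have measure at
least some $\mu>0$. By~\ref{C:limit}, we can refine the cells so that each has
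a shadow of measure less than $\mu$.

Let $\Sigma$ be the subshift of those two-sided sequences of cells, indexed by
the standard integers, all of whose finite blocks have nonempty cylinders.
By~\ref{L:cyl}, it has at most $c_0j$ blocks of length $j$, for a standard
$c_0$. We check that $\Sigma$ has finitely many minimal subshifts. Any finitely
many of them have disjoint sets of blocks of length $j$, for large $j$.

An infinite minimal subshift has at least $j$ blocks of length $j$,
by~\cite{MH}. So there are at most $c_0$ of these.

Next, consider a periodic sequence that is the itinerary of an entire tour. The
darts on the tours with this itinerary form an invariant set, which has a loose
port. As in~\ref{L:cyl}, the set therefore contains a dart bearing one of the
special ports. So there are finitely many such sequences, up to shift.

Any other periodic sequence in $\Sigma$ is followed by some tour for a
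nonstandard time, by overspill, and is then abandoned. This gives at least
$j/2-1$ blocks of length $j$ that follow it for at least $j/2$ steps and then
deviate. For large $j$, different periodic orbits give different blocks. So
there are finitely many of these too.

Each periodic minimal subshift has a block whose cylinder is null. Otherwise,
by compactness, the germs with that itinerary would form a nonempty closed
subset of one cell, invariant under a power of $g$. By~\ref{T:im}, it would
contain a minimal component of that power, contrary to the choice of $\mu$. Fix
one null cylinder for each periodic minimal subshift, independently of $\eps$.

For each infinite minimal subshift and each $j$, one of its cylinders of length
$j$ has perimeter at most $3c_0$ and contains at most a fraction $3/j$ of all
darts. Take $j$ large, and let $Y$ be the union of these cylinders and the null
ones. Suppose that segments of tours of every standard length avoided $Y$. A
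limit of their itineraries would be a point of $\Sigma$ in which none of the
chosen blocks occurs. Its orbit closure would contain a minimal subshift with
the same property, which is absurd.
\end{proof}

Let $F$ consist of the ends of the wires of $M$, the isolated vertices of $L'$,
and the ends of those edges of $L$ whose ends are not within distance $b$ in
$L'$. This set is thin, and it is null by~\ref{C:limit} and~\ref{P:forest}.
Take as terminals of $L'$ the elements of $F$ and the sources of the darts in
$Y$. Every component of $L'$ contains a terminal. Let $S'$ be the set of nodes,
in the sense of section~\ref{S:word}. We establish three properties of $S'$.

\emph{First}, each component of $L'-S'$ is a tree, joined to $S'$ by at most
two edges. The tours run through all its darts in at most two segments. So
these components have a standard bound on their sizes, by~\ref{C:tour}.

\emph{Second}, $S'$ has bounded perimeter. Lift $L'$ and its terminals to the
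set of ports of $G$, by joining each port of $x$ to the same port of $fx$
whenever $L'$ has the corresponding edge. The nodes of the lifted graph are the
ports of the vertices of $S'$. Consider the involution that exchanges the two
ports of each wire, fixing those wired to $\top$ or $\bot$. It preserves the
lifted edges and terminals, with a bounded number of exceptions, because $L'$
is thin and the set of terminals has bounded perimeter. By~\ref{L:nodes}, it
preserves the nodes, with a bounded number of exceptions. This is the required
bound.

\emph{Third}, $|S'|$ is at most a bounded multiple of $\eps N$. Indeed, $|S'|$
is at most three times the number of terminals plus twice the cycle rank of
$L'$, and we claim that this rank is null. Delete from $L'$ the edges whose
sources are within $\delta N$ of an end of an interval on which their generator
is a translation, including the points of subdivision. Their number is at most
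a bounded multiple of $\delta N$. By~\ref{P:trim},~\ref{P:forest}
and~\ref{C:limit}, all vertices outside a null set now lie in components that
are trees. As $\delta$ is arbitrary, the claim follows.

Finally, let $S$ be the set of vertices within distance $b$ of $S'$ in $L'$. It
has bounded perimeter, and its size is at most a bounded multiple of $\eps N$.
The ends of an edge of $L-S$ are joined by a path in $L'-S'$. So each tower of
$S$ lies in one component of $L'-S'$, and the height of $S$ is standard. A
vertex of a tower that is adjacent to $S$ in $L$ is within distance $2b$ of
$S'$ in $L'$. By the first property, a tower has boundedly many such vertices.
Thus $S$ is a $c$-section for a bounded $c$. It remains only to rescale $\eps$.
\end{proof}

\section{Solvability is decidable}\label{S:decide}

We can now dispose of the assumption made in section~\ref{S:limit}.

\begin{proposition}\label{P:standard}
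In any model of $\mathsf T$, a minimal solution of a standard system has
standard size.
\end{proposition}

\begin{proof}
Suppose not. Take $c$ from~\ref{P:sections}, and the corresponding standard
number $\nu$ from~\ref{P:pump}. Since the heights in~\ref{P:sections} are
standard, we can choose $c$-sections $S_1,\dots,S_\nu$, one after the other, so
that $\nu\,h(S_i)\,|S_j|<N$ whenever $i<j$. This contradicts~\ref{P:pump}.
\end{proof}

\begin{theorem}\label{T:main}
There is an algorithm that decides whether a system of equations between
$2$-cells of an anchored computad has a solution.
\end{theorem}

\begin{proof}
We may discard the unknowns that occur in no equation. Whether given values of
the unknowns form a solution can be checked by comparing diagrams,
by~\ref{P:cells}. Search simultaneously for a solution, and for a proof in
$\mathsf T$ that there is none. Since $\mathsf T$ is true, whichever is found
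gives the correct answer.

Suppose that there is no such proof. By the completeness theorem, the system
has a solution in some model of $\mathsf T$. By the least number principle, it
has a minimal one there. Its size is standard by~\ref{P:standard}, and so are
the numbers of ports of its vertices, by~\ref{P:few}. After renaming the new
indets, it is a solution in the ordinary sense. So the search terminates.
\end{proof}

\begin{corollary}
There is a recursive function $\beta$ such that every solvable system written
with $n$ symbols has a solution of size at most $\beta(n)$.
\end{corollary}

\begin{proof}
For each of the finitely many such systems, decide whether it is solvable and,
if so, find a solution.
\end{proof}

\section{Concluding remarks}

The proof gives no estimate for $\beta$. Context unification is in PSPACE,
by~\cite{J}, and we do not know whether a comparable bound holds for
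theorem~\ref{T:main}.

Two cases remain outside the scope of the theorem. The first is that of
$2$-computads having both indets with identity domains and indets with identity
codomains. Their diagrams can have components that float inside a face, and the
tree of first outputs, on which lemma~\ref{L:order} rests, is no longer
available. The second is that of cells of dimension three or more. For
many-to-one cells, the theorem of~\cite{HMZ} provides trees in every dimension.
For other cells, we know of no substitute for claim~\ref{C:area}, which
expresses the fact that a $2$-cell contains the inside of each of its cycles.

\end{document}
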